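\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[hidelinks]{hyperref}

\def\a{\alpha}\def\b{\beta}\def\g{\gamma}\def\d{\delta}\def\l{\lambda}
\def\i{^{-1}}\def\<{\langle}\def\>{\rangle}
\def\brk{{\breve k}}\def\brE{{\breve E}}
\def\bx{{\mathbf x}}\def\by{{\mathbf y}}\def\bz{{\mathbf z}}
\def\BF{\mathbb F}\def\BG{\mathbb G}\def\BQ{\mathbb Q}\def\BR{\mathbb R}\def\BZ{\mathbb Z}
\def\CA{\mathcal A}\def\CF{\mathcal F}\def\CL{\mathcal L}\def\CM{\mathcal M}\def\CN{\mathcal N}\def\CR{\mathcal R}
\def\sH{\mathsf H}\def\sJ{\mathsf J}\def\sN{\mathsf N}\def\sP{\mathsf P}\def\sQ{\mathsf Q}\def\sT{\mathsf T}\def\sV{\mathsf V}
\def\fl{\mathfrak l}\def\hK{\widehat K}\def\ov{\overline}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\val}{val}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Nm}{Nm}
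\DeclareMathOperator{\cind}{c-ind}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Supercuspidal representations from tame tori]{Supercuspidal representations from tame tori in all residue characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct deep level Deligne-Lusztig representations for tamely ramified maximal tori of $p$-adic groups and compute the intertwining between any two of them. We impose no condition on the residue field and use no Howe factorization. As an application, conjugacy classes of tame elliptic regular pairs parametrize pairwise distinct irreducible supercuspidal representations, for every prime $p$.
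\end{abstract}

\maketitle

\section{Introduction}
Characters of elliptic maximal tori are a basic source of supercuspidal representations. Using the construction of Yu \cite{Yu}, Kaletha \cite{Kal} attached an irreducible supercuspidal to each tame elliptic regular pair $(T,\phi)$, and showed that it determines the pair up to conjugacy. He assumes that $p$ is odd, is good for $G$ and does not divide $|\pi_1(G_{\rm der})|$. Then $\phi$ has a Howe factorization along a chain of twisted Levi subgroups. Yu's construction has since been extended to small primes \cite{FS,Tak}, but its input is still such a chain, and for small $p$ a character of a torus need not provide one.

A geometric approach was initiated by Lusztig \cite{Lu79,Lu04} and developed in \cite{CS,Chan,Nie}, among other works. For \emph{unramified} tori it is now available for all $p$. Liu, Nie and Yu \cite{LNY1} proved a dimension formula for intertwining spaces under a triviality condition $(\dag)$ on $\phi$. In \cite{LNY2} they removed $(\dag)$ for elliptic tori, and identified their representations with those of Lusztig for convex Borel subgroups. For \emph{tamely ramified} elliptic tori, Ivanov and Nie \cite{IN} gave a construction and an inner product formula, assuming that $p>2$ and that $\phi$ has a Howe factorization. In this paper we treat tame tori without any of these assumptions.

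\medskip

Let $G$ be a connected reductive group over a non-archimedean local field $k$ of residue characteristic $p$. Let $T$ be a maximal torus which splits over a tame Galois extension $E/k$, and let $S\subseteq T$ be its maximal unramified subtorus. Let $\phi:T(k)\to\ov\BQ_\ell^\times$ be a smooth character. For a root $\a$ of $T$ let $r_\a\ge0$ be the depth of the character $\phi\circ\Nm_{E/k}\circ\a^\vee$ of $E^\times$. We call $(T,\phi)$ a \emph{tame pair} if
\[\tag{$\ast$}\text{every root $\a$ with $r_\a=0$ is nontrivial on $S$.}\]

\begin{remark}
If $T$ is unramified, then $(\ast)$ holds for every $\phi$. In general $(\ast)$ says that inertia preserves a positive system among the roots with $r_\a=0$. This is part of the definition of a regular pair in \cite{Kal}, and it is also assumed in \cite{IN}.
\end{remark}

Fix a point $\bx$ of the building of $G$ over $k$ in the apartment of $T$. Let $K$ be the parahoric subgroup at $\bx$ over the completed maximal unramified extension $\brk$, and let $F$ be the Frobenius map. We treat two cases together:
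\begin{itemize}
\item[(P)] $T$ is arbitrary and $\Theta=T(k)\cap K$;
\item[(E)] $T$ is elliptic and $\Theta=T(k)$.
\end{itemize}
Put $\hK=\Theta K$. In \S\ref{sec:rep} we define a virtual representation $\CR=\CR(T,\phi)$ of $\hK^F=\Theta K^F$. Primed symbols will refer to a second tame pair $(T',\phi')$ and a point $\bx'$, in the same case (P) or (E). Our first main result is the following.

\begin{theorem}\label{main}
For every $g\in G(k)$ we have
\[\dim\Hom_{\hK^F\cap{}^g\hK'^F}(\CR,{}^g\CR')=\bigl|\{n\in\hK^Fg\hK'^F;\ {}^nT'=T,\ {}^n\phi'|_\Theta=\phi|_\Theta\}/\Theta\bigr|.\]
\end{theorem}

When $T=T'$ is unramified, $\phi=\phi'$ and $\bx=\bx'$, case (P) is \cite[Theorem 1.2]{LNY1} without $(\dag)$, and for elliptic $T$ it is the formula proved in \cite{LNY2}.

\begin{corollary}\label{irr}
The representation $\CR$ is independent of the auxiliary choices in its construction. Moreover, $\pm\CR$ is irreducible if and only if $\phi|_\Theta$ has trivial stabilizer in $(N_G(T)\cap\hK)^F/\Theta$.
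\end{corollary}

Let $W_\phi$ be the stabilizer of $\phi$ in $N_G(T)(k)/T(k)$. We call $(T,\phi)$ \emph{regular} if $W_\phi=1$. In case (E), whenever $\pm\CR$ is a genuine representation, we put
\[\pi(T,\phi)=\cind_{T(k)K^F}^{G(k)}\pm\CR(T,\phi).\]

\begin{theorem}\label{cusp}
Let $(T,\phi)$ and $(T',\phi')$ be tame pairs with $T$ and $T'$ elliptic.
\begin{enumerate}
\item If $\pm\CR$ is genuine, then $\pi(T,\phi)$ is a finite direct sum of irreducible supercuspidals, and its endomorphism algebra has dimension $|W_\phi|$.
\item If $(T,\phi)$ is regular, then $\pm\CR$ is genuine and $\pi(T,\phi)$ is an irreducible supercuspidal.
\item For regular pairs, $\pi(T,\phi)\cong\pi(T',\phi')$ if and only if the pairs are $G(k)$-conjugate.
\end{enumerate}
\end{theorem}

Thus Kaletha's parametrization has an analogue over every local field, including those with residue field $\BF_2$. Example \ref{ex} gives a ramified regular pair in ${\rm Sp}_6$ with no Howe factorization.

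The method also applies to Lusztig's representations $R_B(\phi)$ for an \emph{arbitrary} Borel subgroup. The following result was obtained in \cite{Nie} for Howe factorizable characters.

\begin{theorem}\label{lusztig}
Assume we are in case (P), that $T$ and $T'$ are unramified, and that $\bx=\bx'$. For every Borel subgroup $B'\supseteq T'$ over $\brk$ we have
\[\<\CR(T,\phi),R_{B'}(\phi')\>_{K^F}=\bigl|\{n\in K^F;\ {}^nT'=T,\ {}^n\phi'|_\Theta=\phi|_\Theta\}/\Theta\bigr|.\]
\end{theorem}

We do not prove that $R_B(\phi)=\CR(T,\phi)$ for every $B$ when $T$ is elliptic; see \S\ref{sec:lusztig} for the difficulty. Nor do we compare $\pi(T,\phi)$ with the representations of \cite{Yu,Kal} when those are defined.

Several ingredients come from earlier work. Our groups are variants of those of Roche \cite{Roc} and of \cite{LNY1}, and Lemma \ref{depth} is a form of \cite[Lemma 3.1]{LNY1}. A multiplicative local system replaces $(\dag)$ in \cite{LNY2}. Lagrangian subspaces are used for ramified tori in \cite{IN}, where the idea is attributed to X.~Zhu. The torus action in \S\ref{sec:dim} goes back to \cite{DL}. The main new step is in \S\ref{sec:vanish}. There we refine the extremal root argument of \cite{LNY1} to determine the support of the intertwining between two different pairs over a splitting field, in a form which descends along tame inertia.

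\medskip

In \S\ref{sec:pre} we fix notation. The representations are constructed in \S\ref{sec:roots} and \S\ref{sec:rep}. In \S\ref{sec:vanish} and \S\ref{sec:dim} we prove Theorems \ref{main} and \ref{cusp}, and in \S\ref{sec:lusztig} we prove Theorem \ref{lusztig}.

\section{Preliminary}\label{sec:pre}
Let $\BF_q$ be the residue field of $k$, normalize $\val(k^\times)=\BZ$, and fix a prime $\ell\ne p$. We identify $G$ with $G(\brk)$. Bounded subgroups are viewed as perfect pro-algebraic groups over $\ov\BF_q$ via positive loops. We write ${}^gh=ghg\i$ and $L(h)=h\i F(h)$.

\subsection{Tame descent}
We take $E$ large enough to split all tori under discussion. Put $\brE=E\brk$ and $I=\Gal(\brE/\brk)$. The order $e$ of $I$ is prime to $p$. Let $E_m/E$ be the unramified extension of degree $m$. Subgroups of $G(\brE)$ are written in sans serif type, and their $I$-fixed points in ordinary type. We use the following standard facts.
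\begin{itemize}
\item If $I$ acts on a connected pro-unipotent group $\sQ$, then $\sQ^I$ is connected and $H^1(I,\sQ)=1$. If $I$ acts on a finite $p$-group $Q$, then $Q=Q^I[Q,I]$.
\item For $s>0$ and $I$-fixed $\by$, the Moy-Prasad groups satisfy $G(\brE)_{\by,s}^I=G_{\by,s}$. Likewise $\sT_{0+}^I=T_{0+}$, where $\sT=T(\brE)$. See \cite{KP}.
\item A parahoric subgroup is the stabilizer of a point in the kernel of the Kottwitz map, and the intersection of two parahoric subgroups is connected \cite{HR}. In particular, $T(k)\cap K$ does not depend on $\bx$.
\end{itemize}

\subsection{The maximal torus}
Let $\CA$ be the reduced apartment of $T$ over $\brE$. The point $\bx\in\CA$ is fixed by $\Gal(\brE/k)$, and it is the only such point if $T$ is elliptic. Fix a Chevalley system $(u_\a)$ over $E$, which gives an origin in $\CA$. The \emph{$\by$-level} of a root element $u_\a(a)$ is $\a(\by)+\val(a)$. For $\a+\b\neq0$ we have
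\begin{equation}\label{C1}
[u_\a(a),u_\b(b)]=\prod_{\g=i\a+j\b,\ i,j\ge1}u_\g(C_\g a^ib^j)
\end{equation}
with $C_\g\in\BZ$. For $\val(ab)>0$ we have
\begin{equation}\label{C2}
{}^{u_\a(a)}u_{-\a}(b)=u_{-\a}\Bigl(\frac b{1+ab}\Bigr)\,\a^\vee(1+ab)\,u_\a\Bigl(\frac{-a^2b}{1+ab}\Bigr).
\end{equation}
Put $M=Z_G(S)$. A subscript $M$ denotes intersection with $M$. Let $\ov S\subseteq S(\brk)$ be the torus of Teichm\"uller points, and let $T_0$ be the parahoric subgroup of $T$.

\subsection{Local systems}\label{ss:loc}
All local systems have rank one and finite order. By Chebotarev's theorem, on a smooth connected variety they are determined by their trace functions. We write $H_c^*=\sum_i(-1)^iH_c^i$ and use three standard facts.
\begin{enumerate}
\item A nontrivial multiplicative local system on a connected group has no compactly supported cohomology.
\item Pulling back along a fibration whose fibers are homogeneous spaces of connected unipotent groups does not change $H_c^*$.
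\item If a torus $D$ and a finite group act on $(Y,\CM)$ and the actions commute, then $H_c^*(Y,\CM)=H_c^*(Y^D,\CM)$ as virtual representations of the finite group. This follows from \cite[Theorem 3.2]{DL}, applied to the finite cover defined by $\CM$.
\end{enumerate}

\section{Filtration of the root system}\label{sec:roots}
Let $\chi=\phi\circ(\Nm_{E_m/k})^{1/e}$, a character of the pro-$p$ group $T(E_m)_{0+}$. We omit $m$ from the notation: identities involving $\chi$ are meant on $E_m$-points for all sufficiently divisible $m$. Norm maps of tame extensions are surjective on each step of the positive filtration. Hence $r_\a$ is the depth of $\chi\circ\a^\vee$ and does not depend on $E$. It is Galois invariant, and $r_{-\a}=r_\a$.

Fix a nontrivial character $\psi$ of $\BF_p$, extended to finite fields by the trace, and a uniformizer $\varpi_E$ of $E$. If $r_\a>0$, there is $c_\a\ne0$ such that
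\begin{equation}\label{top}
\chi\bigl(\a^\vee(1+\varpi_E^{er_\a}[\tau])\bigr)=\psi(c_\a\tau).
\end{equation}

\subsection{A result on commutators}
\begin{lemma}\label{depth}
In \eqref{C1} we have $r_\g\le\max\{r_\a,r_\b\}+2\val(C_\g)$. Consequently, if $u_\a(a)$ and $u_\b(b)$ have $\by$-levels $m_1,m_2\ge0$ and $\max\{r_\a,r_\b\}<2(m_1+m_2)$, then each factor in \eqref{C1} has $\by$-level $>r_\g/2$.
\end{lemma}
\begin{proof}
We may assume $C=C_\g$ is nonzero in $k$. We have $\g^\vee=(i|\a|^2\a^\vee+j|\b|^2\b^\vee)/|\g|^2$. By the rank two commutator formulas, the coefficients are integers unless $\a,\b$ are short and $\g$ is long, and then $C=\pm|\g|^2/|\a|^2$. So $C\g^\vee\in\BZ\a^\vee+\BZ\b^\vee$.

Put $r=\max\{r_\a,r_\b\}$. If $\val(t-1)>r+2\val(C)$, Hensel's lemma gives $t=u^C$ with $\val(u-1)>r$. Hence $\chi(\g^\vee(t))=\chi((C\g^\vee)(u))=1$, which is the first statement. The second follows since the factor has level at least $m_1+m_2+\val(C)$.
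\end{proof}

\subsection{The group $\sJ$}
Choose $\l\in X_*(S)\otimes\BR$ with $\a(\l)\neq0$ for all roots $\a$ nontrivial on $S$. Put $\by=\bx+\epsilon\l$ with $\epsilon>0$ small. We call $u_\a(a)$ \emph{good} if its $\by$-level is $\ge r_\a/2$, and \emph{strict} if it is $>r_\a/2$. Let $\Delta=-\Delta$ be the set of roots for which equality can occur. These roots are trivial on $S$. By $(\ast)$, every good root element therefore has positive $\by$-level.

Choose an $I$-stable set $\Psi$ of roots trivial on $S$ as follows. For each $I$-orbit $O$ of such roots, $\Psi$ contains exactly one of $O$ and $-O$ if $O\ne-O$, and is disjoint from $O$ if $O=-O$. We define $I$-stable groups
\[\sH^+\subseteq\sJ\subseteq\sH.\]
Here $\sH^+$ is generated by $\sT_{0+}$ and the strict root elements. We obtain $\sJ$ by adding the good root elements with root in $\Psi$, and $\sH$ by adding all good root elements. These groups are normalized by $\Theta$ and by the bounded part of $\sT$. Moreover $H\subseteq G_{\by,0+}\subseteq K$.

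\begin{proposition}\label{group}
\begin{enumerate}
\item For any positive system, each of the three groups is the product of its negative root subgroups, $\sT_{0+}$ and its positive root subgroups.
\item The character $\chi$ extends uniquely to a character of $\sJ$ trivial on its root elements.
\item The group $\sH$ normalizes $\sH^+$ and preserves $\chi|_{\sH^+}$. The quotient $\sV=\sH/\sH^+$ is a vector group $\bigoplus_{\a\in\Delta}\sV_\a$ with $\dim\sV_\a=1$.
\item Order $\Delta$, and let $\sigma(v)\in\sH$ be the ordered product of the Teichm\"uller lifts of the coordinates of $v\in\sV$. Then
\[\chi\bigl(\sigma(v)\sigma(v')\sigma(v+v')\i\bigr)=\psi(\b(v,v')),\qquad\b(v,v')=\sum_{\a\in\Delta,\ \a>-\a}c_\a v_\a v'_{-\a}.\]
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{depth}, for two good root elements all factors in \eqref{C1} are strict. So the products $U^\pm$ of the positive and of the negative root subgroups are groups. Let $T^1\subseteq\sT_{0+}$ be generated by the elements $\a^\vee(1+ab)$ with $u_\a(a),u_{-\a}(b)$ among the generators. By \eqref{C2}, the set $U^-T^1U^+$ is unchanged when the positive system is changed by a simple reflection. It is thus stable under left multiplication by every root subgroup, so it is a group. It is normalized by $\sT_{0+}$ and meets $\sT$ in $T^1$. This proves (1). (The argument is that of \cite[6.4.9]{BT}.)

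For $\sJ$ we always have $\val(ab)>r_\a$, because $\Psi\cap-\Psi=\emptyset$. Hence $\chi(T^1)=1$, and (2) follows.

Finally, the commutator of two good root elements lies in $\sH^+$. By \eqref{C1} and \eqref{C2}, $\chi$ is trivial on it unless the roots are opposite and neither element is strict. In that case its value is given by \eqref{top}. The commutator of a good root element with $\sT_{0+}$ is strict, and so is the error in adding two Teichm\"uller lifts. This gives (3) and (4).
\end{proof}

Let $\CL$ be the multiplicative local system on $T_{0+}$ attached to $\phi$ by the Lang isogeny. Pull it back along $\Nm_{\brE/\brk}^{1/e}:\sT_{0+}\to T_{0+}$, and then along the projection $\sJ\to\sT_{0+}$ given by (1). The resulting local system has trace function $\chi$. By (2) it is multiplicative, and it is invariant under $I$ and under conjugation by $\Theta$ and $T_0$. We denote it, and its restriction to $J$, again by $\CL$. The pair $(J,\CL)$ does not change when $E$ is enlarged.

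The form $\omega(v,v')=\b(v,v')-\b(v',v)$ is alternating and nondegenerate. It is $I$-invariant, since $\psi\circ\omega$ is the value of $\chi$ on commutators. As $p\nmid e$, it remains nondegenerate on $V=\sV^I=H/H^+$.

\begin{lemma}\label{lag}
We have $V\subseteq\bigoplus_{\a\in\Psi\cup-\Psi}\sV_\a$, and $\fl=J/H^+$ is Lagrangian in $V$. Moreover $H=JH_M$, and $H_M$ is an $F$-stable subgroup of $G_{\bx,0+}$.
\end{lemma}
\begin{proof}
For an $I$-orbit $O\subseteq\Delta$, the space $(\bigoplus_{\a\in O}\sV_\a)^I$ has dimension at most one. If $O=-O$, it carries a nondegenerate alternating form and so vanishes. This gives the first two claims. The others hold because the roots in $\Delta$ lie in $M$, and the roots of $M$ take the same values at $\bx$ and $\by$.
\end{proof}

\section{The deep level Deligne-Lusztig representation}\label{sec:rep}
\subsection{The construction}
Let $N=G_{\bx,r+}$, with $r$ so large that $N\subseteq J$ and $\CL$ descends to $J/N$. Put
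\[X=\{h\in\hK/N;\ L(h)\in J/N\},\qquad\CF=L^*\CL.\]
The group $\hK^F\times\Theta$ acts on $(X,\CF)$ by $(g,t):h\mapsto ght\i$. We define
\[\CR(T,\phi)=\sum_i(-1)^iH_c^i(X,\CF)_{\phi\i},\]
where the subscript denotes the largest quotient on which $\Theta$ acts by $\phi\i$. Each term is finite dimensional, since $\Theta$ permutes the intersections of $X$ with the cosets of $K$ transitively. By \S\ref{ss:loc}(2), $\CR$ does not depend on $r$.

\begin{lemma}\label{homotopy}
The group $T(k)_{0+}$ acts on $H_c^i(X,\CF)$ by $\phi\i$.
\end{lemma}
\begin{proof}
For $t\in T_{0+}$ we have $L(ht\i)={}^tL(h)\,L(t)\i$. The pullback $L^*\CL$ is canonically trivial on $T_{0+}$, so $\CF$ is equivariant for the connected group $T_{0+}$. A connected group acts trivially on cohomology. On $T(k)_{0+}$, the action defined above differs from this one by $\phi\i$.
\end{proof}

\begin{remark}\label{compare}
Let $T$ be unramified. Suppose $J=DT_{0+}$, where $D\supseteq N$ is a connected subgroup normalized by $T_0$ on which $\CL$ is trivial, and $D\cap T_{0+}$ is connected and $F$-stable. The multiplication map $L\i(D)\times T_{0+}\to L\i(J)$ is the quotient by $T(k)_{0+}(D\cap T_{0+})$, and it trivializes $\CF$. So in case (P), $\CR$ is the $\phi$-part of $H_c^*(L\i(D/N),\ov\BQ_\ell)$ for right translation. Taking $D=F\mathcal I_\phi^\dag N$, we recover the representation of \cite{LNY1} when $(\dag)$ holds.
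\end{remark}

\subsection{The intertwining space}
Fix $g\in G(k)$. In case (P) put $\Gamma=1$. In case (E) let $\Gamma$ be the lattice of values at a uniformizer of the $k$-rational central cocharacters of $G$. If $\phi\ne\phi'$ on $\Gamma$, both sides of Theorem \ref{main} vanish. Otherwise we twist by an unramified character of $G(k)$ and assume that $\phi$ and $\phi'$ are trivial on $\Gamma$. From now on we divide all spaces by $\Gamma$ without changing notation. They are then of finite type, and $\Theta$ and $\Theta'$ act through finite quotients.

Put $\Omega=\hK g\hK'$, and choose $N\subseteq{}^gN'$, so that $N$ acts trivially on $\Omega/N'$. Consider
\[\Sigma=\{(j,j',w)\in J/N\times J'/N'\times\Omega/N';\ jF(w)=wj'\},\qquad\CM=\CL\i\boxtimes\CL'.\]
The group $\Theta\times\Theta'$ acts by $(j,j',w)\mapsto({}^tj,{}^{t'}j',twt'^{-1})$.

\begin{proposition}\label{geo}
We have $\Omega^F=\hK^Fg\hK'^F$. The left side of Theorem \ref{main} is the multiplicity of $\phi\boxtimes\phi'^{-1}$ in $H_c^*(\Sigma,\CM)$.
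\end{proposition}
\begin{proof}
The set $\Omega$ is a union of double cosets $Kg_1K'$ with $g_1\in\Theta g\Theta'$. Each $K\cap{}^{g_1}K'$ is connected, so the first claim follows from Lang's theorem.

Let $Q=\hK^F\cap{}^g\hK'^F$ act on $X\times X'$ through $d\mapsto(d,g\i dg)$. The map
\[X\times X'\to\Sigma,\qquad(h,h')\mapsto(L(h),L(h'),h\i gh')\]
is a map of \'etale covers of $J/N\times J'/N'$, and its fibers are $Q$-orbits. It is surjective. Indeed, given $(j,j',w)$, choose $h,h'$ with $L(h)=j$ and $L(h')=j'$. Then $hwh'^{-1}$ is $F$-fixed, so by the first claim we can modify $h,h'$ on the left to make it equal to $g$. Hence
\[H_c^*(\Sigma,\CM)=\bigl(H_c^*(X,\CF\i)\otimes H_c^*(X',\CF')\bigr)^Q.\]
Lefschetz numbers of automorphisms of finite order are integers \cite[Proposition 3.3]{DL}. Applying this to the cover defined by $\CF$ shows that $H_c^*(X,\CF\i)$ is dual to $H_c^*(X,\CF)$, and the statement follows.
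\end{proof}

\section{Cohomological vanishing results}\label{sec:vanish}
We call $w$ \emph{relevant} for $(J,J')$ if $\CL\cong{}^w\CL'$ on the identity component of $J\cap{}^wJ'$. This depends only on $JwJ'$. We define relevance for $(\sH^+,\sH'^+)$ in the same way. By Proposition \ref{group}(3), it depends only on $\sH w\sH'$. Both notions involve only quotients of finite type, so we may test them on $E_m$-points.

\subsection{The split case}
Choose generic points $\bz$ and $\bz'$ very close to $\by$ and $\by'$. The $\by$-levels form a discrete set. So any inequality used below for $\bz$-levels implies the corresponding weak inequality for $\by$-levels.

The group $\sP=G(\brE)_{\bz,0+}$ is the pro-unipotent radical of an Iwahori subgroup, and it contains $\sH$. Define $\sP'$ similarly. The Bruhat decomposition reads
\begin{equation}\label{bruhat}
G(\brE)=\bigsqcup_n\sP n\sP',\qquad n\in\{n\in G(\brE);\ {}^nT'=T\}/\sT'_{0+}.
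\end{equation}
If $u_\b(b)\in\sP$ is not good, its \emph{defect} is $r_\b$ minus its $\bz$-level. The defect lies strictly between $0$ and $r_\b$. For $s>0$ put $\sN_s=\sH^+\cap G(\brE)_{\bz,s+}$. This group is generated by $\sT_{s+}$ and the strict root elements of $\bz$-level $>s$.

\begin{lemma}\label{conj}
Let $a=\prod_\b u_\b(a_\b)\in\sP$ be a product over a positive system. Assume that each factor is good or has defect $\le s$.
\begin{enumerate}
\item The element $a$ normalizes $\sN_s$ and preserves $\chi|_{\sN_s}$.
\item Suppose $u_\a(a_\a)$ has defect $s$, and let $\d=u_{-\a}(c)$ with $\val(a_\a c)\ge r_\a$. Then $\d$ is strict, ${}^a\d\in\sH^+$, and $\chi({}^a\d)=\chi(\a^\vee(1+a_\a c))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $u=u_\b(b)\in\sP$ be good or of defect $\le s$, and let $m_1\ge0$ be its $\by$-level. Let $\d$ be an element of $\sT_{s+}$, or a strict root element of $\bz$-level $\ge s$ and $\by$-level $m_2$. We claim that $\d\i\,{}^u\d$ lies in $\sN_s$. We also claim that $\chi$ is trivial on it, except when $\d=u_{-\b}(c)$ has $\bz$-level $s$ and $\val(bc)=r_\b$, where its value is $\chi(\b^\vee(1+bc))$.

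If $\d\in\sT_{s+}$, then $\d\i\,{}^u\d$ is a root element whose level exceeds that of $u$ by more than $s$. It is strict if $u$ is good. Otherwise its $\bz$-level exceeds $r_\b>0$, and it is again strict.

Let $\d=u_\g(c)$ with $\g\neq-\b$. All factors in \eqref{C1} have $\bz$-level $>s$. We have $r_\g<2m_2$. We also have $r_\b\le2m_1$ if $u$ is good, and $r_\b\le m_1+m_2$ otherwise. So all factors are strict by Lemma \ref{depth}.

Let $\d=u_{-\b}(c)$. Then $\val(bc)$ is the sum of the levels of $u$ and $\d$, computed at either point. Hence $\val(bc)>s$ and $\val(bc)\ge r_\b$, with equality only if $\d$ has $\bz$-level $s$. By \eqref{C2}, $\d\i\,{}^u\d$ is a product of $\b^\vee(1+bc)$ and two strict root elements of $\bz$-level $>s$. This proves the claim.

Applying the claim to the generators of $\sN_s$ gives (1). In (2), the element $\d$ has $\bz$-level $\ge s$, and it is strict because $u_\a(a_\a)$ is not good. We conjugate by the factors of $a$ one at a time. By the claim and (1), only the factor with root $\a$ changes the value of $\chi$.
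\end{proof}

\begin{proposition}\label{split}
If $w\in G(\brE)$ is relevant for $(\sH^+,\sH'^+)$, then $w\in\sH n\sH'$ for some $n$ with ${}^nT'=T$ and ${}^n\chi'=\chi$ on $\sT_{0+}$.
\end{proposition}
\begin{proof}
We use \eqref{bruhat} and conjugate the primed data by $n$. Thus we may assume $T=T'$ and $w\in\sP\sP'$. The roots with $\a(\bz-\bz')>0$ form a positive system. Let $U^\pm$ be the corresponding unipotent groups. Then $\sP\cap U^-\subseteq\sP'$ and $\sP'\cap U^+\subseteq\sP$. So, after multiplying $w$ on the right by an element of $\sT_{0+}$, we can write
\[w=ab,\qquad a=\prod_{\a>0}u_\a(a_\a)\in\sP,\qquad b=\prod_{\a<0}u_\a(b_\a)\in\sP'.\]
Relevance says that
\begin{equation}\label{rel}
\chi({}^a\d)=\chi'({}^{b\i}\d)\quad\text{for all $\d$ in the identity component of }{}^{a\i}\sH^+\cap{}^b\sH'^+.
\end{equation}

Suppose some factor is not good, where the factors of $b$ are measured with the primed data. Let $s$ be the largest defect among all factors of $a$ and $b$. By symmetry we may assume that it is attained by $u_\a(a_\a)$. Lemma \ref{conj}(1) applies to $a$ and $\sN_s$, and also to $b$ and $\sN'_s$. Taking $\d\in\sT_{s+}$ in \eqref{rel} gives $\chi=\chi'$ on $\sT_{s+}$. Since $r_\a>s$, it follows that $r'_\a=r_\a$.

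Now let $\d$ run over the connected group $\{u_{-\a}(c);\ \val(a_\a c)\ge r_\a\}$. As $\a(\bz-\bz')>0$, the $\bz'$-level of $\d$ is $>s$. Its $\by'$-level is at least its $\by$-level, which is $>r_\a/2=r'_\a/2$. Hence $\d\in\sN'_s$ and $\chi'({}^{b\i}\d)=\chi'(\d)=1$. By Lemma \ref{conj}(2) and \eqref{top}, however, $\chi({}^a\d)$ is not identically $1$. This contradicts \eqref{rel}.

So all factors are good and $w\in\sH\sH'$. Then $1$ is relevant, which gives $\chi=\chi'$ on $\sT_{0+}$.
\end{proof}

\subsection{Descent}
Let $\CN$ be the set of $n\in G(\brk)$ such that ${}^nT'=T$ and ${}^n\CL'\cong\CL$ on $T_{0+}$. For $n\in\CN$ we have ${}^n\chi'=\chi$, so $n$ matches the depths $r'_\a$ with the depths $r_\a$. The points $\by$ and $n\by'$ are $I$-fixed and hence differ by an element of $X_*(S)\otimes\BR$. Therefore
\begin{equation}\label{HM}
{}^nH'_{M'}=H_M,\qquad{}^nH'^+_{M'}=H^+_M.
\end{equation}
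By \eqref{bruhat}, the double coset $JnJ'$ determines $nT'_{0+}$.

\begin{proposition}\label{support}
If $w\in G(\brk)$ is relevant for $(J,J')$, then $w\in J\CN J'$.
\end{proposition}
\begin{proof}
Let $\sQ$ be the identity component of $\sH^+\cap{}^w\sH'^+$. The group $\sQ^I$ is connected and lies in $J\cap{}^wJ'$. So $\chi\i\cdot{}^w\chi'$ is an $I$-invariant character of $\sQ$ which is trivial on $\sQ^I$. By invariance it is also trivial on $[\sQ,I]$, hence on $\sQ$. Thus $w$ is relevant for $(\sH^+,\sH'^+)$, and $w\in\sH n\sH'$ as in Proposition \ref{split}.

This double coset is $I$-stable, so $n\sT'_{0+}$ is $I$-stable by \eqref{bruhat}. As $H^1(I,\sT'_{0+})=1$, we may take $n\in\CN$. The decompositions $w=anb$ with $a\in\sH$ and $b\in\sH'$ form a torsor under $\sH\cap{}^n\sH'$. This group is connected by Proposition \ref{group}(1). So the torsor has an $I$-fixed point, that is, $w\in HnH'$.

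Conjugate the primed data by $n$. By Lemma \ref{lag} and \eqref{HM}, we may assume that $w\in H_M$, with image $\bar w\in V$. The connected group $J_M\cap J'_M$ is normal in $H_M$ and maps onto $\fl\cap\fl'$. On it we have $\chi=\chi'$, and ${}^w\chi'$ differs from $\chi'$ by $\psi(\pm\omega(\bar w,\cdot))$. Relevance therefore gives $\bar w\in(\fl\cap\fl')^\perp=\fl+\fl'$. Hence $w\in J_MJ'_M$.
\end{proof}

The set $\CN\cap\Omega$ is a finite union of cosets $c=nT'_0$. Let $\Sigma_c\subseteq\Sigma$ be the locus where $w\in JcJ'$.

\begin{corollary}\label{cells}
We have $H_c^*(\Sigma,\CM)=\sum_cH_c^*(\Sigma_c,\CM)$.
\end{corollary}
\begin{proof}
The identity component of $J\cap{}^wJ'$ acts on the fiber of $\Sigma$ over $w$ by $(j,j')\mapsto(uj,{}^{w\i}u\,j')$. Under this action $\CM$ transforms by $\CL\i\otimes{}^w\CL'$. If $w$ is not relevant, the fiber has no cohomology by \S\ref{ss:loc}(1). Now apply Proposition \ref{support} and base change.
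\end{proof}

\section{The dimension formula}\label{sec:dim}
\subsection{A torus action}
Fix $c$, and pull $\Sigma_c$ back along the map $(a,n,b)\mapsto w=anb\i$ on $J\times c\times J'$. Its fibers are homogeneous under the connected unipotent group $(J\cap{}^nJ')\times T'_{0+}$, so $H_c^*$ is unchanged. After substituting $j=aj_1$ and $j'=bj'_1$, we obtain
\[\widetilde\Sigma_c=\{(j_1,a,j_1',b,n);\ j_1F(a)F(n)=nj'_1F(b)\}.\]
Here $j_1,a\in J/N$ and $j_1',b\in J'/N'$, while $n\in c$ and the equation are taken modulo $N'$. The local system becomes $\CL\i\boxtimes\CL\i\boxtimes\CL'\boxtimes\CL'$, and we still call it $\CM$.

Let $D$ be the identity component of $\{(s,s')\in\ov S\times\ov S{}';\ L(s)={}^{F(n)}L(s')\}$, which depends only on $c$. This torus surjects onto both factors. It acts on $(\widetilde\Sigma_c,\CM)$ by
\[(j_1,a,j'_1,b,n)\mapsto({}^sj_1,\ {}^{F\i(s)}a,\ {}^{s'}j'_1,\ {}^{F\i(s')}b,\ sns'^{-1}),\]
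and the action commutes with the stabilizer of $c$ in $\Theta\times\Theta'$.

At a fixed point we have $j_1,a\in J_M$ and $j'_1,b\in J'_{M'}$. By Lemma \ref{lag} and \eqref{HM}, the equation then gives
\[n\i F(n)\in H'_{M'}N'\cap N_G(T')=T'_{0+}.\]
Hence $n\in n_0T'_{0+}$ for some $n_0\in c^F$. In that case $D=\{({}^ns',s')\}$, which fixes $n$. So the fixed loci, for all $c$ together, form the disjoint union of the varieties
\[Y_{n_0}=\{(j_1,a,j'_1,b,n)\in\widetilde\Sigma_c;\ j_1,a\in J_M,\ j'_1,b\in J'_{M'},\ n\in n_0T'_{0+}\},\]
where $n_0$ runs over $(\CN\cap\Omega)^F/T'(k)_{0+}$. The stabilizer of $Y_{n_0}$ in $\Theta\times\Theta'$ is the product of $1\times T'(k)_{0+}$ and $\Theta_{n_0}=\{({}^{n_0}t',t');\ t'\in\Theta'\}$.

\subsection{The cohomology of $Y_{n_0}$}
\begin{lemma}\label{fix}
The group $1\times T'(k)_{0+}$ acts on each $H_c^i(Y_{n_0},\CM)$ by $\phi'^{-1}$. As a virtual representation of $\Theta_{n_0}$, $H_c^*(Y_{n_0},\CM)$ is the trivial representation.
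\end{lemma}
\begin{proof}
An element $t\in T'_{0+}$ acts on $Y_{n_0}$ by $(j'_1,b,n)\mapsto(tj'_1F(t)\i,{}^tb,nt\i)$. The first statement follows as in Lemma \ref{homotopy}.

For the second, write $n=n_0t$ and put
\[g_1=j_1,\quad g_2=F(a),\quad g_3={}^{n_0}(tj_1'),\quad g_4={}^{n_0}F(bt\i).\]
Then $t$ is a free variable which does not enter $\CM$, so we may drop it. The remaining variety is
\[Y=\{(g_i)\in J_1\times J_2\times J_3\times J_4;\ g_1g_2=g_3g_4\},\]
taken modulo the same congruence subgroups as before. Here $J_1=J_M$, $J_2=FJ_1$, $J_3={}^{n_0}J'_{M'}$ and $J_4=FJ_3$. Each $J_i$ is the group $J_M$ attached to $(T,\phi)$ and a suitable set $\Psi_i$. The trace function of $\CM$ is $\chi(g_1)\i\chi(g_2)\i\chi(g_3)\chi(g_4)$, where $\chi$ is extended to each $J_i$ as in Proposition \ref{group}(2). The group $\Theta_{n_0}$ acts through conjugation by $\Theta$.

Let $v_i\in\fl_i=J_i/H_M^+$ be the image of $g_i$. This defines a fibration of $Y$ over the vector space
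\[\Lambda=\{(v_i)\in\textstyle\prod_i\fl_i;\ v_1+v_2=v_3+v_4\},\]
whose fibers are homogeneous under $(H^+_M)^3$. Over $\brE$ write $g_i=h_i\sigma(v_i)$ with $h_i\in\sH^+$, so that $\chi(g_i)=\chi(h_i)$. By Proposition \ref{group}(3) and (4), the equation $g_1g_2=g_3g_4$ gives
\[\chi(h_1h_2)\,\psi(\b(v_1,v_2))=\chi(h_3h_4)\,\psi(\b(v_3,v_4)).\]
Hence $\CM$ is the pullback of the Artin-Schreier sheaf on $\Lambda$ attached to the function $\b(v_1,v_2)-\b(v_3,v_4)$.

Let $\BG_m$ act on $\sV_\a$ with weight $1$ for $\a\in\Psi$, and with weight $-1$ for $\a\in-\Psi$. By Lemma \ref{lag}, this defines an action on $V$ whose only fixed point is $0$. It preserves $\b$ and each $\fl_i$. It also commutes with $\Theta$, which acts by scalars on each $\sV_\a$. By \S\ref{ss:loc}(3), $H_c^*(Y,\CM)$ is the stalk at $0$. This is the stalk of $\CM$ at $(1,1,1,1)$, on which $\Theta$ acts trivially.
\end{proof}

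\begin{proof}[Proof of Theorem \ref{main}]
By Corollary \ref{cells} and \S\ref{ss:loc}(3), we have
\[H_c^*(\Sigma,\CM)=\sum_{n_0}H_c^*(Y_{n_0},\CM).\]
The orbits of $\Theta\times\Theta'$ on the summands are indexed by $\Theta\backslash(\CN\cap\Omega)^F$. By Lemma \ref{fix} and Frobenius reciprocity, the orbit of $n_0$ contains $\phi\boxtimes\phi'^{-1}$ once if ${}^{n_0}\phi'=\phi$ on $\Theta$, and does not contain it otherwise. Any $n\in G(k)$ with ${}^nT'=T$ and ${}^n\phi'|_\Theta=\phi|_\Theta$ lies in $\CN$. The theorem now follows from Proposition \ref{geo}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{irr}]
Take $g=1$ and $(T',\phi',\bx')=(T,\phi,\bx)$, with possibly different choices of $\l$ and $\Psi$. Then $\<\CR,\CR\>$, $\<\CR,\CR'\>$ and $\<\CR',\CR'\>$ all equal the order of the stabilizer. Both statements follow.
\end{proof}

\subsection{Construction of irreducible supercuspidals}
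We use the following criterion \cite[\S11.4]{BH}. Let $\tau$ be an irreducible representation of an open subgroup of $G(k)$ which contains the center and is compact modulo the center. If no element outside this subgroup intertwines $\tau$, then $\cind\tau$ is irreducible and supercuspidal.

\begin{proof}[Proof of Theorem \ref{cusp}]
As $T$ is elliptic, $N_G(T)(k)$ lies in the stabilizer $G(k)_\bx$ of $\bx$. Suppose $\pm\CR$ is genuine. By Theorem \ref{main}, only elements of $G(k)_\bx$ intertwine it. Its induction to $G(k)_\bx$ is a finite direct sum of irreducible representations, each of which satisfies the criterion. Summing Theorem \ref{main} over all double cosets gives
\[\dim\Hom_{G(k)}(\pi(T,\phi),\pi(T,\phi))=|W_\phi|.\]
This proves (1). Part (2) follows from (1) and Corollary \ref{irr}. For two regular pairs, the same summation shows that $\dim\Hom_{G(k)}(\pi(T,\phi),\pi(T',\phi'))$ is nonzero exactly when the pairs are conjugate. This proves (3).
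\end{proof}

\begin{example}\label{ex}
Let $k$ have characteristic $2$. Let $k_2/k$ be the unramified quadratic extension and $k'/k$ a totally ramified cubic extension. The norm one torus $T$ of $k'k_2/k'$ is a tame elliptic maximal torus of ${\rm Sp}_6$. Put $\phi=\phi_1\cdot(\phi_2\circ\Nm_{k'k_2/k_2})$. Here $\phi_2$ has order $2$ and depth $1$, while $\phi_1$ has depth $1/3$ and is nontrivial on the roots of unity of odd order.

The second factor of $\phi$ has depth $1$ along the coroots $e_i$ and is trivial along the coroots $e_i\pm e_j$. Along $e_1,e_2,e_3$, the leading terms of $\phi_1$ differ by cube roots of unity. So $r_\a=1$ for long roots and $r_\a=1/3$ for short roots, and $(\ast)$ holds. The short roots are not closed under addition, so $\phi$ has no Howe factorization.

An element of $W_\phi$ commutes with inertia, so it is a cyclic permutation up to sign. It fixes the second factor of $\phi$, and hence fixes $\phi_1$. The leading term of $\phi_1$ forces the permutation to be trivial, and the tame part of $\phi_1$ forces the sign to be $+$. Thus $(T,\phi)$ is regular, and $\pi(T,\phi)$ is an irreducible supercuspidal.
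\end{example}

\section{Comparison with Lusztig's representations}\label{sec:lusztig}
Let $T$ and $T'$ be unramified and $\bx=\bx'$. We take $E/k$ unramified, so that $M=T$ and $\sH^+=\sH=J$. Let $B'=T'U'$ be a Borel subgroup, and let $N'=G_{\bx,r+}$ with $r$ at least the depth of $\phi'$. Lusztig's representation $R_{B'}(\phi')$ is the $\phi'$-part of $H_c^*$ of the variety
\[X_r=\{h\in K/N';\ L(h)\in(U'\cap K)N'/N'\}.\]

\begin{proof}[Proof of Theorem \ref{lusztig}]
Put $J'=T'_{0+}(U'\cap K)N'$, and let $\CL'$ be pulled back from $T'_{0+}/T'_{r+}$. By the argument of Remark \ref{compare}, $R_{B'}(\phi')$ is the representation attached to $(J',\CL')$ in \S\ref{sec:rep}. We check Proposition \ref{support} for a relevant $w\in K$.

By the Bruhat decomposition of $K$, we can write $w=anb$. Here $n\in K$ satisfies ${}^nT'=T$, we have $b\in U'\cap K$, and $a\in\sP$ lies in the opposite of ${}^nU'$. Suppose $a$ has a factor which is not good, and choose one of largest defect. The elements $\d$ of Lemma \ref{conj}(2) lie in ${}^n(U'\cap K)$, so ${}^n\chi'(\d)=1$. But $\chi({}^a\d)$ is not identically $1$, which contradicts relevance. Hence $a\in J$. Then $n$ is relevant, so $n\in\CN$.

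The double coset $JnJ'$ again determines $nT'_{0+}$, and $J\cap{}^nJ'$ is connected. So Proposition \ref{geo}, Corollary \ref{cells} and the proof in \S\ref{sec:dim} apply with $g=1$, $H_M=T_{0+}$ and $H'_{M'}=T'_{0+}$.
\end{proof}

Theorems \ref{main} and \ref{lusztig} together give the following.

\begin{corollary}
For every Borel subgroup $B\supseteq T$, the difference $\nu_B=R_B(\phi)-\CR(T,\phi)$ is orthogonal to $\CR(T',\phi')$ for all unramified pairs $(T',\phi')$ at $\bx$. In particular,
\[\<R_B(\phi),R_B(\phi)\>=\bigl|{\rm Stab}_{(N_G(T)\cap K)^F/\Theta}(\phi|_\Theta)\bigr|+\<\nu_B,\nu_B\>.\]
\end{corollary}

For elliptic $T$ and convex $B$, we have $\nu_B=0$ by \cite{LNY2}. For elliptic $T$ and Howe factorizable $\phi$, the scalar product formula stated in \cite{Chan} would give $\nu_B=0$ for every $B$. Its proof goes through the cohomology of the fibers of $X_r\to X_{r-1}$, and we make no use of it. For a general $B$ these fibers can have extra components, as the next example shows. We have not been able to decide whether their contributions always cancel.

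\begin{example}
Let $G={\rm GL}_6$ over $\BF_q(\!(t)\!)$. Let $\mathcal V$ be the standard flag of $\ov\BF_q^{\,6}$, and let $\mathcal V'$ be the flag of the ordered basis $e_3,e_5,e_2,e_6,e_4,e_1$. Their relative position is a $6$-cycle. Choose $(T,B)$ so that $B$ and $FB$ are in this position. Then $T$ is elliptic.

Put $\xi=(e_2+e_3)\otimes(e_4^*+e_6^*)$. In both flags, step $3$ is the first to contain ${\rm im}\,\xi$, and step $4$ is the first not contained in $\ker\xi$. So the two flags are conjugate under the parabolic subgroup stabilizing ${\rm im}\,\xi\subset\ker\xi$. By Lang's theorem, $\mathcal V'=L(a)\mathcal V$ for some $a$ in this subgroup. The flag $a\mathcal V$ comes from a point $h\in X_0$ with $\xi\in\Ad(h)\mathfrak u$.

The fiber of $X_1\to X_0$ over $h$ is $\{A\in\mathfrak g;\ F(A)-A\in\Ad(h)\mathfrak u\}$. On it, $A\mapsto\tr(\xi A)$ is a surjection onto $\BF_q$ which is invariant under the right action of $\mathfrak t^F$. So $\mathfrak t^F$ is not transitive on the connected components of this fiber.
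\end{example}

\end{document}
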